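\documentclass[leqno,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Systolic inequalities for mixed volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mixed Riemannian volume of $n$ arbitrary metrics on a closed essential $n$-manifold is proved to be at least a dimensional constant times the product of their systoles. This gives a lower bound of B\'ezout type for the average number of solutions of a system of smooth equations. Gromov's bound for the simplicial volume and Guth's theorem on the Urysohn width are also extended from one metric to $n$ metrics. As a consequence, every essential Riemannian manifold carries a random noncontractible loop whose mean density is bounded pointwise in terms of the systole. The method is to cut the manifold in all metrics simultaneously, using a new version of the local lemma.
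\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $X$ be a closed connected smooth manifold of dimension $n$. A {\it Finsler convex set} $\cE$ in $X$ is a continuous family of compact convex sets $\cE(x)\subset T_x^*X$. In this paper all $\cE(x)$ are symmetric about the origin. Their support functions are seminorms on the tangent spaces, so that $\cE$ assigns a length to every curve. The {\it systole} $\sys(\cE)$ is the infimum of the lengths of noncontractible loops. Given $n$ Finsler convex sets, put
\begin{equation}\label{M}
\fM(\cE_1,\ldots,\cE_n)=\frac{n!}{2^n}\int_X D_n(\cE_1,\ldots,\cE_n),
\end{equation}
where the density $D_n$ is the mixed volume of $\cE_1(x),\ldots,\cE_n(x)$, see Sect.\,\ref{prelim}. If the seminorms come from quadratic forms $g_1,\ldots,g_n$ then
$$\fM=\frac{n!\,{\rm v}_n}{2^n}\,\vol_{g_1,\ldots,g_n}(X),$$
where ${\rm v}_n$ is the volume of the unit ball in ${\mathbb R}^n$ and $\vol_{g_1,\ldots,g_n}$ is the {\it mixed Riemannian volume} of Akhiezer and Kazarnovskii \cite{AK2}. Their Crofton formula for products shows that the average number of solutions of $n$ independent random equations on $X$ has the form (\ref{M}). The $\cE_i$-length of a curve is then the average number of solutions of the $i$-th equation on that curve. See also \cite{AK1}, \cite{ZK}.

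This formula is a smooth counterpart of the B\'ezout and BKK theorems. In those theorems, however, the number of solutions is a topological quantity. On projective space it is the product of degrees, and the degree of an equation is found by restricting it to a line. One can ask whether anything of this survives in the smooth case. Our main result says that the lower bound survives, with noncontractible loops in place of lines:
\begin{equation}\label{main}
\fM(\cE_1,\ldots,\cE_n)\ \ge\ c_n\,\sys(\cE_1)\cdot\ldots\cdot\sys(\cE_n).
\end{equation}
Here $X$ is any {\it essential} manifold, i.e., the classifying map of $X$ to $K(\pi_1(X),1)$ cannot be deformed into the $(n-1)$-skeleton. Real projective spaces, tori and all aspherical manifolds are essential.

For $\cE_1=\ldots=\cE_n$ inequality (\ref{main}) is Gromov's systolic inequality \cite{Gr1}. The difference between the two is already visible for conformal metrics $\rho_i^2g$. Gromov's theorem bounds the product of their systoles by $\prod\|\rho_i\|_{L^n}$, whereas (\ref{main}) bounds it by $\int\prod\rho_i$, which can be much smaller. Products of lengths of different loops in a single metric are estimated in \cite{BKP}, \cite{ABHK}. Dual mixed volumes, which are a different notion, are applied to systoles in \cite{AP}. We are not aware of an earlier inequality for several unrelated metrics on a general essential manifold.

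The short proofs of Gromov's inequality \cite{Gu1}, \cite{Pa}, \cite{Na} descend to a minimal separating hypersurface. If such a hypersurface is constructed for the first metric then its area is controlled in the balls of the first metric, while the next step needs control in the balls of the second one. Nor can one bound its total area, because of the systolic freedom modulo 2 found by Freedman \cite{Fr}, see also \cite{ABG}. We therefore construct all $n$ separating sets at the same time.

To formulate the results, assume first that all seminorms are norms. Let $B_i(x,r)$ denote the open balls of the $i$-th metric and let $\mu$ be the measure with density $\frac{n!}{2^n}D_n(\cE_1,\ldots,\cE_n)$, so that $\mu(X)=\fM$. Fix $R_1,\ldots,R_n>0$. A closed set $H\subset X$ is called {\it $i$-separating} if each component of $X\setminus H$ lies in some ball $B_i(x,2R_i/5)$. The letters $c_n,C_n$ stand for positive constants depending only on $n$.

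\begin{theorem}\label{cutting}
{\rm (i)} If $\mu(B_i(x,R_i))\le c_nR_1\cdots R_n$ for all $i$ and $x$ then there exist $i$-separating sets $H_i$, $i=1,\ldots,n$, with $H_1\cap\ldots\cap H_n=\emptyset$.

{\rm (ii)} In general, there exist $i$-separating sets $H_i$ with
$$\#(H_1\cap\ldots\cap H_n)\le C_n\,V\log^n(2+V),\qquad V=\frac{\mu(X)}{R_1\cdots R_n}.$$
\end{theorem}

\noindent
For equal metrics and radii, (i) is Guth's theorem on the Urysohn width \cite{Gu2}, which had been conjectured by Gromov.

Let $\|X\|$ denote the simplicial volume. For a nonzero class $\alpha\in H^1(X;A)$, where $A$ is a commutative ring, let $\sys_\alpha(\cE)$ be the infimum of the lengths of loops on which $\alpha$ does not vanish. In the next theorem the seminorms may be degenerate.

\begin{theorem}\label{systolic}
Let $\cE_1,\ldots,\cE_n$ be Finsler convex sets in $X$.

{\rm (i)} If $X$ is essential then {\rm (\ref{main})} holds.

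{\rm (ii)} If $X$ is orientable and $\|X\|>0$ then
$$\fM(\cE_1,\ldots,\cE_n)\ge c_n\,\frac{\|X\|}{\log^n(2+\|X\|)}\,\prod_{i=1}^n\sys(\cE_i).$$

{\rm (iii)} If $\alpha_1\smile\ldots\smile\alpha_n\ne0$, where $\alpha_i\in H^1(X;A)$, then
$$\fM(\cE_1,\ldots,\cE_n)\ge c_n\prod_{i=1}^n\sys_{\alpha_i}(\cE_i).$$
\end{theorem}

\noindent
For one metric, (ii) is Theorem 6.4.D$'$ in \cite{Gr1}. Even in that case, (i) fails on inessential orientable manifolds \cite{Ba}, and the order of growth in (ii) is attained by surfaces \cite{BS}. Our constants are explicit, but we make no claim that they are close to the best ones.

The inequalities of Loewner and Pu are proved by integral geometry, namely, by averaging over a family of noncontractible loops which covers the surface evenly. For graphs in the projective plane such families are provided by a theorem of Lins \cite{Li}. Since (\ref{M}) is linear in each argument, Theorem \ref{systolic} can be dualized. It turns out that Crofton data of this kind exist on every essential manifold.

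\begin{theorem}\label{loops}
Let $(X,g)$ be an essential Riemannian manifold. There is a probability measure $P$ on the space of noncontractible Lipschitz loops in $X$, such that
$$\int {\rm length}(\gamma\cap E)\,dP(\gamma)\ \le\ C_n\,\frac{\vol_g(E)}{\sys(g)^{n-1}}$$
for every Borel set $E\subset X$, the length being counted with multiplicity.
\end{theorem}

\noindent
Gromov's inequality is recovered by taking $E=X$.

The two parts of Theorem \ref{cutting} occupy Sect.\,\ref{random} and Sect.\,\ref{count}. Theorems \ref{systolic} and \ref{loops} are deduced in Sect.\,\ref{mixedsys}. Sect.\,\ref{examples} contains the resulting lower bounds for the average number of solutions of a system and for the number of common points of $n$ families of hypersurfaces.

\section{Preliminaries}\label{prelim}

In Sections \ref{prelim}--\ref{count} the sets $\cE_1,\ldots,\cE_n$ are fixed and define norms. The corresponding distances are denoted by $d_1,\ldots,d_n$.

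\medskip
\noindent
{\it Mixed densities.} Let $A_1,\ldots,A_k\subset T_x^*X$ be compact convex sets. Vectors $\xi_1,\ldots,\xi_k\in T_xX$ define a linear map $T_x^*X\to{\mathbb R}^k$. Following \cite{AK2}, we write $D_k(A_1,\ldots,A_k)(\xi_1,\ldots,\xi_k)$ for the mixed volume of the images of $A_1,\ldots,A_k$. For a subset $J\subset\{1,\ldots,n\}$ with $k$ elements put
$$\delta_J=\frac{k!}{2^k}\,D_k(\cE_j,\ j\in J),\qquad \delta_\emptyset=1.$$
For smooth bodies, $\delta_J$ is the product of the norms with indices in $J$ in the ring of normal densities \cite{AK1}. It defines a measure on every $k$-dimensional submanifold, the counting measure if $k=0$. For $k=n$ we get $\mu$. The density of $\mu$ is continuous and positive, so there is a number $\kappa>0$, depending on the metrics, such that
\begin{equation}\label{kappa}
\mu(B_i(x,r))\ge\kappa r^n\qquad\text{for all } i,\ x \text{ and } r\le1.
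\end{equation}

\medskip
\noindent
{\it Coarea inequality.} A smooth function $f$ is called {\it $i$-admissible} if $df(x)\in\cE_i(x)$ for all $x$. Suppose $0<p<q$ and $0<h<q-p$. Smoothing a truncated function of $d_i(x,\cdot)$ with slope less than 1, we obtain an $i$-admissible function $f$ with
\begin{equation}\label{bump}
0\le f\le h,\qquad f=h\ \text{ on } B_i(x,p),\qquad f=0\ \text{ outside } B_i(x,q).
\end{equation}

\begin{lemma}\label{coarea}
Let $M\subset X$ be a submanifold of dimension $k=|J|$, let $i\in J$, and let $f$ be $i$-admissible. Then for any Borel function $u\ge0$ on $M$
$$\int_{\mathbb R}\Bigl(\int_{M\cap\{f=t\}}u\,\delta_{J\setminus i}\Bigr)dt\le\int_Mu\,\delta_J.$$
\end{lemma}

\begin{proof}
By Sard's theorem we may discard the critical points of $f|_M$. At any other point $x$, choose a basis $\xi_1,\ldots,\xi_k$ of $T_xM$ with $df(\xi_1)=1$ and $df(\xi_2)=\ldots=df(\xi_k)=0$. The formula for a mixed volume with a segment \cite[Sect.\,5.3]{Sc} gives
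$$k\,D_k([-df,df],A_2,\ldots,A_k)(\xi_1,\ldots,\xi_k)=2\,D_{k-1}(A_2,\ldots,A_k)(\xi_2,\ldots,\xi_k).$$
Since $[-df,df]\subset\cE_i(x)$ and mixed volumes are monotone, it follows that $\delta_{J\setminus i}(\xi_2,\ldots,\xi_k)\le\delta_J(\xi_1,\ldots,\xi_k)$. Now apply Fubini's theorem in charts having $f$ as the first coordinate.
\end{proof}

\noindent
{\it Systems of cuts.} A {\it cut} consists of a smooth function $f$, a number $t$ and an index $i\in\{1,\ldots,n\}$, called its type. The sets $\{f>t\}$ and $\{f=t\}$ are its {\it domain} and its {\it level}. A {\it system} is a finite sequence of cuts in general position. This means that, at every point, the differentials $df$ of the cuts whose levels contain the point are linearly independent. Given a system and smooth functions $f_1,\ldots,f_N$, Sard's theorem shows that appending the cuts $(f_j,t_j)$ produces a system for almost all $(t_1,\ldots,t_N)$.

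The {\it wall} of a cut is the part of its level lying outside the domains of all earlier cuts of the same type. We use the following notation:

- $H_i$ is the union of all walls of type $i$;

- $Y_i$ is the complement of the union of all domains of type $i$.

\noindent
Both sets are closed. The points of $H_1\cap\ldots\cap H_n$ are called {\it corners}. A system is {\it complete} if all $Y_i$ are empty.

In a complete system, every component $U$ of $X\setminus H_i$ lies in a domain of type $i$. Indeed, take the first cut of type $i$ whose domain meets $U$. As $U$ misses the earlier domains of this type and the wall of this cut, it misses the whole level. Being connected, it is contained in the domain.

\medskip
\noindent
{\it The measure of a system.} Take a subset $I\subset\{1,\ldots,n\}$ and choose one wall of each type $i\in I$. The intersection $Z$ of these walls is called a {\it stratum}, and we write $I=I(Z)$. For $I=\emptyset$ we have $Z=X$. A stratum is a closed subset of a submanifold of dimension $n-|I|$, namely, of the intersection of the corresponding levels. Thus $\delta_J$, where $J$ is the complement of $I$, defines a measure $\mu_Z$ on $Z$. For $w>0$ consider the finite measure
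$$\nu_w=\sum_Zw^{|I(Z)|}\mu_Z$$
on $X$, the sum being taken over all $I$ and all choices of walls. It increases with $w$ and when cuts are appended. We always have $\nu_w\ge\mu$, with equality for the empty system. Every corner is an atom of $\nu_w$ of mass $w^n$.

\section{Random cuts and separating sets}\label{random}

This section is devoted to Theorem \ref{cutting}\,(i). We derive it from a statement about extending systems (Prop.\,\ref{complete}), which will be used once more in Sect.\,\ref{count}. Put
$$K=(n+1)\,10^{n(n+1)},\qquad \varepsilon=\frac1{16K^2},$$
and, for $s\in{\mathbb Z}$,
$$r_s=10^{-s-1},\qquad w_s=\varepsilon r_s,\qquad \tau_s=\varepsilon^nr_s^{n+1}.$$

\begin{proposition}\label{complete}
Suppose a system satisfies
\begin{equation}\label{light}
\nu_{w_0}(B_i(x,1))\le\tau_0\qquad\text{for all } i \text{ and all } x\in Y_i.
\end{equation}
Then it extends to a complete system with the same corners, such that every new domain of type $i$ lies in a ball $B_i(x,2/5)$.
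\end{proposition}

\noindent
{\it Proof of Theorem \ref{cutting}\,{\rm (i)}.} Take $c_n=\tau_0$. Since $\mu$ is homogeneous of degree 1 in each $\cE_i$, we may assume that all $R_i=1$. Then the empty system satisfies (\ref{light}). It extends to a complete system without corners, whose sets $H_i$ are $i$-separating.
\hfill$\square$

\medskip
\noindent
As in \cite{Gr1} and \cite{Gu2}, we will cut around a point at the largest scale at which the ball centered there is heavy. The new difficulty is that a ball of one metric can meet arbitrarily many walls of other types. So we have to place the walls in such a way that no light ball of any metric becomes too heavy. This is done by means of two combinatorial lemmas.

Let $G$ be a finite graph, identified with its set of nodes. Let $N(v)$ consist of $v$ and its neighbors. For a function $a:G\to[0,\infty)$ and $E\subset G$ write $a(E)=\sum_{v\in E}a(v)$, and let $\chi_E$ be the indicator function of $E$. Put
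$$\Psi(a)=\min_{\mathcal F}\prod_{E\in\mathcal F}\bigl(1-a(E)\bigr)_+,$$
where $\mathcal F$ runs over all families of pairwise disjoint cliques. The function $\Psi$ is continuous and nonincreasing, and $\Psi(0)=1$. If $\Psi(a)>0$ then $a(E)<1$ for every clique $E$.

\begin{lemma}\label{psi}
For any $a,b:G\to[0,\infty)$ one has
$$\Psi(a)-\Psi(a+b)\le\sum_{v\in G}b(v)\,\Psi(\chi_{G\setminus N(v)}\,a).$$
\end{lemma}

\begin{proof}
Assume first that $b$ is supported at one node $v$. Take a family $\mathcal F$ at which the minimum for $a+b$ is attained. If no member of $\mathcal F$ contains $v$ then $\Psi(a)=\Psi(a+b)$. Otherwise let $v\in E\in\mathcal F$ and $p=\Psi(\chi_{G\setminus E}\,a)$. The number $p$ is the minimum of the products for $a$ over families of cliques lying in $G\setminus E$. Therefore
$$\Psi(a)\le(1-a(E))_+\,p,\qquad\Psi(a+b)\ge(1-a(E)-b(v))_+\,p,$$
and the difference is at most $b(v)p$. Since $E\subset N(v)$, we have $p\le\Psi(\chi_{G\setminus N(v)}a)$. In the general case, add the values of $b$ one node at a time and use the monotonicity of $\Psi$.
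\end{proof}

\begin{lemma}\label{local}
Let $a_1,\ldots,a_N:G\to[0,\infty)$ be independent random functions, such that
$$\EE\,a_j(G)\le\frac18\ \text{ for every } j,\qquad\sum_j\EE\,a_j(N(v))\le\frac18\ \text{ for every } v.$$
Then, with positive probability, $\sum_ja_j(E)<1$ for all cliques $E$ simultaneously.
\end{lemma}

\noindent
For a family of sets $E$ of bounded overlap, statements of this kind are known from rounding theory \cite{BF}, \cite{HS}. Here the overlap of cliques is unbounded. The induction below is modeled on the proof of the Lov\'asz local lemma \cite{EL}.

\begin{proof}
For $S\subset\{1,\ldots,N\}$ and $W\subset G$ put $a_S=\sum_{j\in S}a_j$ and $F(S,W)=\EE\,\Psi(\chi_Wa_S)$. We show by induction on $|S|$ that, for all $W$,
\begin{align}
F(S\setminus j,W)&\le2F(S,W)\qquad(j\in S),\label{A}\\
F(S,W\setminus N(v))&\le2F(S,W)\qquad(v\in G).\label{B}
\end{align}
For $S=\emptyset$ this is clear because $F=1$. Let $j\in S$. Lemma \ref{psi}, independence and (\ref{B}) for $S\setminus j$ give
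$$F(S\setminus j,W)-F(S,W)\le\sum_v\EE a_j(v)\,F(S\setminus j,W\setminus N(v))\le\frac14F(S\setminus j,W).$$
This proves (\ref{A}) for $S$. Next, put $W'=W\setminus N(v)$ and apply Lemma \ref{psi} to $a=\chi_{W'}a_S$ and $b=\chi_{W\cap N(v)}a_S$. In the term containing the factor $a_j(u)$, replace $a_S$ by the smaller function $a_{S\setminus j}$ under the sign of $\Psi$. By independence,
$$F(S,W')-F(S,W)\le\sum_{j\in S}\sum_{u\in N(v)}\EE a_j(u)\,F(S\setminus j,W'\setminus N(u)).$$
By (\ref{B}) for $S\setminus j$ and (\ref{A}) for $S$, the last factor is at most $4F(S,W')$. So the right-hand side is at most $\frac12F(S,W')$, which proves (\ref{B}) for $S$.

Iterating (\ref{A}), we get $\EE\,\Psi(a_1+\ldots+a_N)\ge2^{-N}>0$.
\end{proof}

\noindent
We can now describe one step of the construction. Primes refer to the extended system.

\begin{lemma}\label{step}
Let $r>0$, $w=\varepsilon r$ and $0<\tau\le w^n$. Suppose a system satisfies
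\begin{equation}\label{hyp}
\nu_w(B_l(x,10r))\le K\tau\qquad\text{for all } l \text{ and all } x\in Y_l.
\end{equation}
Then, for any given $i$, one can append cuts of type $i$ with domains in $d_i$-balls of radius $4r$, so that no new corners appear and

{\rm (a)} $\nu_w(B_i(x,r))\le\tau$ for all $x\in Y_i'$;

{\rm (b)} $\nu_w'(B_l(x,r))\le\nu_w(B_l(x,r))+\tau$ for all $l$ and all $x\in Y_l$.
\end{lemma}

\begin{proof}
Write $\nu=\nu_w$ and consider the set of heavy points
$$T=\{x\in Y_i\ |\ \nu(B_i(x,r))>\tau\}.$$
Choose a maximal subset $\{x_1,\ldots,x_N\}\subset T$ with pairwise $d_i$-distances at least $2r$, and put $O_j=B_i(x_j,4r)$. Every point of $X$ belongs to at most $K$ of the balls $O_j$. Indeed, if $O_k$ meets $O_j$ then $B_i(x_k,r)\subset B_i(x_j,10r)$. The balls $B_i(x_k,r)$ are disjoint and have mass greater than $\tau$, so the claim follows from (\ref{hyp}).

Let $f_j$ be the function (\ref{bump}) with center $x_j$ and $p=2r$, $q=4r$, $h=r$. We will append the cuts $(f_j,t_j)$ for suitable $t_j\in(0,r)$. Their domains lie in the balls $O_j$ and contain the balls $B_i(x_j,2r)$, which cover $T$. Hence (a) holds for any choice of $t_j$.

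For almost all $t\in(0,r)$ define a measure on $X$ by
$$\eta_{j,t}(E)=\sum_{Z:\ i\notin I(Z)}w^{|I(Z)|+1}\int_{E\cap Z\cap\{f_j=t\}}\delta_{J(Z)\setminus i},$$
where $Z$ runs over the strata of the given system and $J(Z)$ is the complement of $I(Z)$. A stratum involves at most one wall of type $i$, so
\begin{equation}\label{increment}
\nu_w'\le\nu+\sum_j\eta_{j,t_j}.
\end{equation}
By Lemma \ref{coarea},
\begin{equation}\label{mean}
\frac1r\int_0^r\eta_{j,t}(E)\,dt\le\frac wr\,\nu(E\cap O_j)=\varepsilon\,\nu(E\cap O_j).
\end{equation}
In particular, the mean value of $\eta_{j,t}(X)$ is at most $\varepsilon K\tau\le w^n/2$. Thus the set of $t\in(0,r)$ with $\eta_{j,t}(X)<w^n$ has measure at least $r/2$. Choose $t_j$ uniformly in this set, independently for different $j$, and put $\eta_j=\eta_{j,t_j}$. A new corner would be an atom of mass $w^n$ of some $\eta_j$, so there are none. By (\ref{mean}) and the bound on the overlap,
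\begin{equation}\label{expect}
\EE\,\eta_j(X)\le2\varepsilon K\tau,\qquad\sum_j\EE\,\eta_j(E)\le2\varepsilon K\,\nu(E).
\end{equation}

It remains to achieve (b). For each $l$, take a finite Borel partition of $X$ into cells of $d_l$-diameter less than $r$. The balls $B_l(x,r)$ with $x\in Y_l$ will be called test balls of type $l$. Let $G$ be the graph whose nodes are the pairs $(l,Q)$, where $Q$ is a cell of the $l$-th partition meeting a test ball of type $l$. Two nodes are adjacent if they have the same $l$ and their cells meet a common test ball of type $l$. If $v=(l,Q)$ and $Q$ meets the test ball $B_l(x,r)$ then, by the triangle inequality, all cells in $N(v)$ lie in $B_l(x,5r)$.

Put $a_j(l,Q)=\eta_j(Q)/\tau$. From (\ref{expect}) and (\ref{hyp}) we get
$$\EE\,a_j(G)\le2n\varepsilon K\le\frac18,\qquad\sum_j\EE\,a_j(N(v))\le2\varepsilon K^2=\frac18.$$
The cells meeting a given test ball cover it and form a clique. By Lemma \ref{local}, with positive probability $\sum_j\eta_j$ gives mass less than $\tau$ to every test ball. General position holds almost surely, so (b) follows from (\ref{increment}).
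\end{proof}

\noindent
{\it Proof of Prop.\,\ref{complete}.} At step $s=0,1,2,\ldots$ we apply Lemma \ref{step} with $r=r_s$, $w=w_s$, $\tau=\tau_s$ and $i\equiv s+1\pmod n$. To see that this is possible, define numbers $b_{l,s}$ by
$$b_{l,0}=\tau_0,\qquad b_{l,s+1}=\begin{cases}2\tau_s&\text{if } l\equiv s+1\pmod n,\\ b_{l,s}+\tau_s&\text{otherwise.}\end{cases}$$
Each type occurs once in any $n$ consecutive steps. Hence $b_{l,s}$ is a sum of at most $n+1$ numbers $\tau_u$ with $u\ge s-n$, and
$$b_{l,s}\le(n+1)\tau_{s-n}=K\tau_s.$$
We claim that before step $s$ the current system satisfies
\begin{equation}\label{invariant}
\nu_{w_s}(B_l(x,10r_s))\le b_{l,s}\qquad\text{for all } l \text{ and all } x\in Y_l.
\end{equation}
For $s=0$ this is (\ref{light}). If (\ref{invariant}) holds for $s$ then so does (\ref{hyp}), and step $s$ can be made. Since $10r_{s+1}=r_s$ and $w_{s+1}<w_s$, assertions (a) and (b) give (\ref{invariant}) for $s+1$.

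If some $Y_l$ is nonempty before step $s$ then, by (\ref{kappa}) and (\ref{invariant}),
$$\kappa r_s^n\le K\varepsilon^nr_s^{n+1}.$$
This is false for large $s$, so the system becomes complete after finitely many steps. No step creates a corner, and all new domains lie in balls of radius $4r_s\le2/5$.
\hfill$\square$

\section{The number of corners}\label{count}

If the mixed volume is large then (\ref{light}) has to be achieved by preliminary cuts. Their cost is estimated in the following proposition, from which we obtain Theorem \ref{cutting}\,(ii). Put $a=\tau_0/(2n)$.

\begin{proposition}\label{prepare}
Let $L$ be a positive integer with $2^{n+1}\mu(X)<(2^L-1)a$. Then there is a system satisfying {\rm (\ref{light})}, such that $\nu_{w_0}(X)\le2^{n+1}\mu(X)$ and every domain of type $i$ lies in a ball $B_i(x,L+3)$.
\end{proposition}

\noindent
{\it Proof of Theorem \ref{cutting}\,{\rm (ii)}.} There is a positive integer $L\le C_n\log(2+V)$, such that the number $\rho=\frac52(L+3)$ satisfies $2^{n+1}\rho^nV<(2^L-1)a$. Rescale the metrics so that all $R_i=\rho$. Then $\mu(X)=\rho^nV$, and Prop.\,\ref{prepare} applies. The resulting system has at most $w_0^{-n}2^{n+1}\rho^nV$ corners. By Prop.\,\ref{complete} it extends to a complete system with the same corners. All domains lie in balls of radius $L+3=2\rho/5$, so the sets $H_i$ are $i$-separating.
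\hfill$\square$

\medskip
\noindent
The next argument adapts the region growing technique for graphs, see e.g.\ \cite{GVY}, to several metrics.

\medskip
\noindent
{\it Proof of Prop.\,\ref{prepare}.} Write $w=w_0$, $\nu=\nu_{w}$, and associate with a system the number
$$\Phi=\sum_Zw^{|I(Z)|}\int_Z\ \prod_{l\notin I(Z)}(1+\chi_{Y_l})\,d\mu_Z\ \ge\ \nu(X).$$
For the empty system $\Phi=2^n\mu(X)$.

Suppose that $\Phi\le2^{n+1}\mu(X)$ and that (\ref{light}) fails for some $i$ and $x\in Y_i$. Let $f$ be the function (\ref{bump}) with center $x$ and $p=2$, $q=L+3$, $h=L$. We claim that, for $t$ in a subset of $(0,L)$ of positive measure, appending the cut $(f,t)$ of type $i$ increases $\Phi$ by at most $a$. Consider the measure
$$m=\sum_{Z:\ i\notin I(Z)}w^{|I(Z)|}\,\chi_{Y_i}\prod_{l\notin I(Z),\ l\ne i}(1+\chi_{Y_l})\cdot\mu_Z$$
and put $M(t)=m(\{f>t\})\le\Phi$. The cut replaces $Y_i$ by $Y_i\setminus\{f>t\}$. Therefore the contribution of the old strata to $\Phi$ drops by $M(t)$. The new strata are the sets $Z\cap Y_i\cap\{f=t\}$ with $i\notin I(Z)$. Denote their contribution by $e(t)$. Since $w\le1$, Lemma \ref{coarea} gives
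$$\int_{k-1}^ke(t)\,dt\le M(k-1)-M(k),\qquad k=1,\ldots,L.$$
If $e(t)>M(t)+a$ for almost all $t$ then $M(k-1)+a\ge2(M(k)+a)$ for each $k$. Hence $\Phi\ge M(0)\ge(2^L-1)a$, contrary to the choice of $L$. This proves the claim.

Starting from the empty system, append such cuts in general position for as long as (\ref{light}) fails. After $k$ cuts we have $\Phi\le2^n\mu(X)+ka$. Two centers of the same type $i$ are at $d_i$-distance at least 2, because the later one lies outside the domain of the earlier one. Their unit balls are thus disjoint, and each has $\nu$-mass greater than $\tau_0$. It follows that $k\tau_0\le n\,\nu(X)\le n\Phi$, i.e., $ka\le\Phi/2$. Consequently, the inequality $\Phi\le2^{n+1}\mu(X)$ is preserved and $k$ is bounded. So the process ends with a system satisfying (\ref{light}).
\hfill$\square$

\section{Mixed systolic inequalities}\label{mixedsys}

Here we pass from separating sets to the topology of $X$ and prove Theorems \ref{systolic} and \ref{loops}. A subset of $X$ is called {\it trivial} if all loops in it are contractible in $X$.

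We need a special case of Gromov's amenable reduction lemma, see \cite[Sect.\,3.2]{Gr2} and \cite{AKa}. Let $X$ be oriented and triangulated. Suppose the vertices are colored in such a way that the vertices of each color span a connected trivial subgraph of the 1-skeleton. Then $\|X\|$ does not exceed the number of $n$-simplices whose vertices have $n+1$ different colors. The count in the following lemma is borrowed from Alpert \cite{Al}.

\begin{lemma}\label{simplicial}
Let $X$ be orientable. If all sets $X\setminus H_i$ of a system are trivial then $\|X\|\le2^n\,\#(H_1\cap\ldots\cap H_n)$.
\end{lemma}

\begin{proof}
The levels are smooth hypersurfaces in general position, so there is a triangulation of $X$ in which they are subcomplexes \cite{Go}. Then all $H_i$ are subcomplexes as well. Label the barycenter of a simplex $\sigma$ by the least $i$ with $\sigma\not\subset H_i$, and by $n+1$ if $\sigma$ is a corner. An edge of the barycentric subdivision whose ends are both labeled $i$ is disjoint from $H_i$, and no edge has both ends labeled $n+1$. Take as colors the components of the subgraphs spanned by the vertices with a given label. By the reduction lemma, $\|X\|$ is at most the number of flags $\sigma_0\subset\ldots\subset\sigma_n$, $\dim\sigma_k=k$, with pairwise different labels.

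Labels do not increase along a flag. If they are all different then $\sigma_0$ is a corner and $\sigma_k\subset H_1\cap\ldots\cap H_{n-k}$. By general position, exactly $n$ levels pass through $\sigma_0$, one of each type, and near $\sigma_0$ they coincide with $H_1,\ldots,H_n$. Thus $H_1\cap\ldots\cap H_{n-k}$ is a $k$-dimensional manifold near $\sigma_0$. For a given $\sigma_{k-1}$ this leaves two choices of $\sigma_k$.
\end{proof}

\noindent
{\it Proof of Theorem \ref{systolic}.} Add to each $\cE_i$ a small multiple of the unit ball of a Riemannian metric. The systoles do not decrease and $\fM$ changes arbitrarily little. So we may assume that all seminorms are norms.

Recall that a loop in $B_i(x,2R_i/5)$ is freely homotopic to a product of loops of $\cE_i$-length less than $R_i$. To see this, divide it into short arcs and join the division points to $x$. Hence, for $R_i=\sys(\cE_i)$, the complement of an $i$-separating set is trivial. For $R_i=\sys_{\alpha_i}(\cE_i)$, the class $\alpha_i$ vanishes on this complement.

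(i) Let $R_i=\sys(\cE_i)$ and suppose $\mu(X)\le c_nR_1\cdots R_n$. By Theorem \ref{cutting}\,(i), $X$ is covered by $n$ trivial open sets $X\setminus H_i$. The universal covering $\widetilde X\to X$, with group $\pi$, has a section over each of them. These sections and a partition of unity define an equivariant map from $\widetilde X$ to the join of $n$ copies of $\pi$, which is a free $\pi$-complex of dimension $n-1$. Therefore the classifying map of $X$ factors, up to homotopy, through a complex of dimension $n-1$. By cellular approximation $X$ is not essential.

(ii) Let $R_i=\sys(\cE_i)$. The sets $H_i$ constructed in the proof of Theorem \ref{cutting}\,(ii) come from a system. By Lemma \ref{simplicial},
$$\|X\|\le2^nC_nV\log^n(2+V).$$
If $V\le\|X\|$ then we replace $V$ by $\|X\|$ under the logarithm. If $V>\|X\|$ then the required inequality holds with any $c_n\le\log^n2$.

(iii) Let $R_i=\sys_{\alpha_i}(\cE_i)$. If $\mu(X)\le c_nR_1\cdots R_n$ then $X$ is covered by $n$ open sets, such that $\alpha_i$ vanishes on the $i$-th one. This implies $\alpha_1\smile\ldots\smile\alpha_n=0$.
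\hfill$\square$

\medskip
\noindent
{\it Proof of Theorem \ref{loops}.} Let $\rho>0$ be a continuous function. The mixed Riemannian volume of $\rho^2g,g,\ldots,g$ equals $\int\rho\,d\vol_g$. By Theorem \ref{systolic}\,(i), for a suitable $C_n$ the measure $\sigma=C_n\sys(g)^{1-n}\vol_g$ satisfies
\begin{equation}\label{weighted}
\inf_\gamma\int\rho\,d\ell_\gamma\le\int\rho\,d\sigma.
\end{equation}
Here $\gamma$ runs over noncontractible piecewise smooth loops and $\ell_\gamma$ is the length measure of $\gamma$, regarded as a measure on $X$.

Let $\mathcal Q$ be the convex set of measures of the form $\sum p_j\ell_{\gamma_j}+\beta$, where the sum is a finite convex combination and $\beta\ge0$. Then $\sigma$ lies in the weak-$*$ closure of $\mathcal Q$. Otherwise the Hahn--Banach theorem gives a continuous $\rho$ with $\int\rho\,d\sigma<\inf_{\lambda\in\mathcal Q}\int\rho\,d\lambda$. As $\beta$ is arbitrary, $\rho\ge0$. The strict inequality persists when a small positive constant is added to $\rho$, and this contradicts (\ref{weighted}).

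The weak-$*$ topology on positive measures is metrizable. So there are finitely supported probability measures $P_k$ on noncontractible loops, such that
$$\limsup_{k\to\infty}\int\Bigl(\int\rho\,d\ell_\gamma\Bigr)dP_k(\gamma)\le\int\rho\,d\sigma$$
for every continuous $\rho>0$. Parametrize all loops by ${\mathbb R}/{\mathbb Z}$ with constant speed. Taking $\rho=1$, we see that the mean values of their Lipschitz constants are bounded. By the theorems of Arzel\`a--Ascoli and Prokhorov, a subsequence of $P_k$ converges to a probability measure $P$ on $C({\mathbb R}/{\mathbb Z},X)$. In this space noncontractible loops form a closed subset, while the Lipschitz constant and the $\rho^2g$-length are lower semicontinuous. Hence $P$ is concentrated on noncontractible Lipschitz loops, and the integral of any continuous $\rho>0$ against $\int\ell_\gamma\,dP$ is at most $\int\rho\,d\sigma$. Thus $\int\ell_\gamma\,dP\le\sigma$.
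\hfill$\square$

\section{Examples}\label{examples}

We translate Theorem \ref{systolic}\,(i) into two statements about intersection points: (1) for random systems of equations; (2) for fixed families of hypersurfaces. Parts (ii) and (iii) of the theorem are translated in the same way.

\medskip
\noindent
{\it Systems of equations.} Let $V_1,\ldots,V_n\subset C^\infty(X)$ be finite-dimensional spaces with scalar products. Consider the systems
\begin{equation}\label{system}
f_1=b_1,\ \ldots,\ f_n=b_n;\qquad 0\ne f_i\in V_i,\ b_i\in{\mathbb R}.
\end{equation}
The $i$-th equation is an affine hyperplane in $V_i^*$. Averages are taken with respect to the motion invariant measure on hyperplanes, normalized so that those meeting a unit segment have measure 1. Define $\deg V_i$ as the infimum, over smooth noncontractible loops, of the average number of solutions of the $i$-th equation on the loop.

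\begin{corollary}\label{bezout}
If $X$ is essential then the average number of solutions of {\rm (\ref{system})} is at least $c_n\deg V_1\cdot\ldots\cdot\deg V_n$.
\end{corollary}

\begin{proof}
Let $h_i$ be the pull-back of the metric of $V_i^*$ under the evaluation map $X\to V_i^*$, and let $\cE_i$ be the family of ellipsoids with support function $\sqrt{h_i}$. By \cite[Prop.\,6.1]{AK2} the average number of solutions is $\fM(\cE_1,\ldots,\cE_n)$. The classical Crofton formula for curves gives $\deg V_i=\sys(\cE_i)$.
\end{proof}

\noindent
The same holds for homogeneous systems $f_1=\ldots=f_n=0$, where $f_i$ is a standard Gaussian element of a Euclidean space of sections of a real line bundle without base points. The formula for the average is local, and one uses the product of spheres instead of Euclidean spaces \cite{AK1}, \cite{AK2}. For instance, take Kostlan polynomials of degrees $m_1,\ldots,m_n$ on ${\mathbb{RP}}^n$. Then $\deg V_i=\sqrt{m_i}$, and the average number of solutions is exactly $\prod\deg V_i$ by the theorem of Shub and Smale \cite{SS}. Thus, up to the factor $c_n$, these systems have the fewest solutions on average among all such smooth systems with the same values of $\deg V_i$.

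\medskip
\noindent
{\it Families of hypersurfaces.} Let ${\mathcal A}_1,\ldots,{\mathcal A}_n$ be finite families of closed embedded two-sided hypersurfaces in $X$. Assume that all these hypersurfaces, taken together, are in general position. Members of one family may intersect each other. Let $A_i$ be the union of the members of ${\mathcal A}_i$.

\begin{corollary}
Let $X$ be essential. Suppose that every smooth noncontractible loop transversal to the members of ${\mathcal A}_i$ crosses them at least $m_i$ times in total. Then
$$\#(A_1\cap\ldots\cap A_n)\ge c_n\,m_1\cdot\ldots\cdot m_n.$$
\end{corollary}

\begin{proof}
For each hypersurface $S$ choose a collar coordinate $u_S$ with $S=\{u_S=0\}$. General position is stable. So there is $\theta>0$, such that for all $|t_S|<\theta$ the shifted hypersurfaces $\{u_S=t_S\}$ are obtained from the given ones by one ambient isotopy. Let $\psi$ be a smooth probability density supported in $(-\theta,\theta)$, and let the $t_S$ be independent with this density. Consider the families of zonotopes
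$$\cE_i=\sum_{S\in{\mathcal A}_i}\psi(u_S)\,[-du_S,du_S].$$
The $\cE_i$-length of a smooth loop is the expected number of its crossings with the shifted members of ${\mathcal A}_i$. Hence $\sys(\cE_i)\ge m_i$. By multilinearity of the mixed volume,
$$\fM(\cE_1,\ldots,\cE_n)=\sum_{S_1\in{\mathcal A}_1,\ldots,S_n\in{\mathcal A}_n}\int_X\prod_i\psi(u_{S_i})\,|du_{S_1}\wedge\ldots\wedge du_{S_n}|.$$
By the area formula, this is the expected number of common points of the $n$ shifted families. That number is always equal to $\#(A_1\cap\ldots\cap A_n)$.
\end{proof}

\begin{thebibliography}{ABHK}

\bibitem[AK1]{AK1} D.\,Akhiezer, B.\,Kazarnovskii, {\it Average number of zeros and mixed symplectic volume of Finsler sets}, Geom. Funct. Anal. 28 (2018), 1517--1547.

\bibitem[AK2]{AK2} D.\,Akhiezer, B.\,Kazarnovskii, {\it Crofton formulae for products}, arXiv preprint, 2020.

\bibitem[Al]{Al} H.\,Alpert, {\it Simplicial volume and 0-strata of separating filtrations}, arXiv:2211.06362.

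\bibitem[ABG]{ABG} H.\,Alpert, A.\,Balitskiy, L.\,Guth, {\it Systolic almost-rigidity modulo 2}, arXiv:2206.01968.

\bibitem[AKa]{AKa} H.\,Alpert, G.\,Katz, {\it Using simplicial volume to count multi-tangent trajectories of traversing vector fields}, Geom. Dedicata 180 (2016), 323--338.

\bibitem[AP]{AP} J.C.\,\'Alvarez Paiva, {\it Dual mixed volumes and isosystolic inequalities}, arXiv:math/0408415.

\bibitem[ABHK]{ABHK} S.\,Avvakumov, A.\,Balitskiy, A.\,Hubard, R.\,Karasev, {\it Systolic inequalities for the number of vertices}, arXiv:2106.10429.

\bibitem[Ba]{Ba} I.K.\,Babenko, {\it Asymptotic invariants of smooth manifolds}, Russian Acad. Sci. Izv. Math. 41 (1993), 1--38.

\bibitem[BKP]{BKP} F.\,Balacheff, S.\,Karam, H.\,Parlier, {\it Minimal length product over homology bases of manifolds}, arXiv:1810.08058.

\bibitem[BF]{BF} J.\,Beck, T.\,Fiala, {\it ``Integer-making'' theorems}, Discrete Appl. Math. 3 (1981), 1--8.

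\bibitem[BS]{BS} P.\,Buser, P.\,Sarnak, {\it On the period matrix of a Riemann surface of large genus}, Invent. Math. 117 (1994), 27--56.

\bibitem[EL]{EL} P.\,Erd\H{o}s, L.\,Lov\'asz, {\it Problems and results on 3-chromatic hypergraphs and some related questions}, in: Infinite and finite sets, vol.\,II, North-Holland, 1975, 609--627.

\bibitem[Fr]{Fr} M.H.\,Freedman, {\it ${\mathbb Z}_2$-systolic-freedom}, Geom. Topol. Monogr. 2 (1999), 113--123.

\bibitem[GVY]{GVY} N.\,Garg, V.\,Vazirani, M.\,Yannakakis, {\it Approximate max-flow min-(multi)cut theorems and their applications}, SIAM J. Comput. 25 (1996), 235--251.

\bibitem[Go]{Go} M.\,Goresky, {\it Triangulation of stratified objects}, Proc. Amer. Math. Soc. 72 (1978), 193--200.

\bibitem[Gr1]{Gr1} M.\,Gromov, {\it Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.

\bibitem[Gr2]{Gr2} M.\,Gromov, {\it Singularities, expanders and topology of maps. I}, Geom. Funct. Anal. 19 (2009), 743--841.

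\bibitem[Gu1]{Gu1} L.\,Guth, {\it Systolic inequalities and minimal hypersurfaces}, Geom. Funct. Anal. 19 (2010), 1688--1692.

\bibitem[Gu2]{Gu2} L.\,Guth, {\it Volumes of balls in Riemannian manifolds and Uryson width}, J. Topol. Anal. 9 (2017), 195--219.

\bibitem[HS]{HS} D.G.\,Harris, A.\,Srinivasan, {\it The Moser--Tardos framework with partial resampling}, arXiv:1406.5943.

\bibitem[Li]{Li} S.\,Lins, {\it A minimax theorem on circuits in projective graphs}, J. Combin. Theory Ser. B 30 (1981), 253--262.

\bibitem[Na]{Na} A.\,Nabutovsky, {\it Linear bounds for constants in Gromov's systolic inequality and related results}, Geom. Topol. 26 (2022), 3123--3142.

\bibitem[Pa]{Pa} P.\,Papasoglu, {\it Uryson width and volume}, Geom. Funct. Anal. 30 (2020), 574--587.

\bibitem[Sc]{Sc} R.\,Schneider, {\it Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge Univ. Press, 2014.

\bibitem[SS]{SS} M.\,Shub, S.\,Smale, {\it Complexity of Bezout's theorem II: volumes and probabilities}, in: Computational algebraic geometry, Progr. Math. 109, Birkh\"auser, 1993, 267--285.

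\bibitem[ZK]{ZK} D.\,Zaporozhets, Z.\,Kabluchko, {\it Random determinants, mixed volumes of ellipsoids, and zeros of Gaussian random fields}, J. Math. Sci. 199 (2014), 168--173.

\end{thebibliography}
\end{document}
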